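\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newtheorem{Theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}{Definition}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]

\title{Divergence of multiple Fourier series at the critical index:\\ The square root of the logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, in every dimension $d\geq 2$, the Bochner-Riesz means of critical order $(d-1)/2$ converge almost everywhere for all functions in $L\sqrt{\log L}$, and that those of an integrable function diverge at rate at most $(\log R)^{1/2+o(1)}$ almost everywhere. In both statements the exponent of the logarithm is lowered from $1$ to $1/2$, the value conjectured for ordinary Fourier series. The proof rests on a form of Vinogradov's method for rough measures.
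\end{abstract}

\tableofcontents

\section{Introduction}

A divergence spectrum records, for each rate, the size of the set where an expansion blows up at that rate. Such spectra were studied for Fourier series by J.-M. Aubry \cite{Au} and by F. Bayart and Y. Heurteaux \cite{BH1,BH2}, and the generic spectrum of wavelet series in $d$ variables was determined by C. Esser and S. Jaffard \cite{EJ}. One value plays a special role in this theory: the rate observed at \emph{almost every} point. Wavelet expansions of integrable functions converge almost everywhere, see \cite{KKR}. Their trigonometric expansions may diverge almost everywhere, but more slowly than any power, so that these spectra do not detect the rate. Finding it is a much older problem.

In one variable, G. H. Hardy \cite{Ha} proved in 1913 that the partial sums of $f\in L^1(\TT)$ satisfy $S_nf(x)=o(\log n)$ almost everywhere. Kolmogorov's example of divergence was strengthened by S. V. Konyagin \cite{Ko1} and recently by M. Gabdullin \cite{Ga}: Every rate $o(\sqrt{\log n})$ can be exceeded everywhere, and divergence occurs in every class $\varphi(L)$ with $\varphi(u)=o(u\sqrt{\log u})$. On the positive side, the Carleson-Hunt theorem was extended to $L\log L\log\log\log L$ by N. Antonov \cite{An}, and convergence in $L\log L$ is announced in \cite{OA}. The square root is expected to be the truth. Konyagin \cite{Ko2} conjectured that $S_nf(x)=o(\sqrt{\log n})$ almost everywhere, and V. Lie \cite[Conjecture 1]{Li} that the Carleson operator maps $L\sqrt{\log L}$ into weak $L^1$.

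In $d$ variables, the role of the partial sums is played, since the work of S. Bochner \cite{Bo}, by the \emph{spherical means of critical order}
\begin{equation}\label{BR}
S_Rf(x)=\sum_{k\in\ZZ^d,\ |k|<R}\Big(1-\frac{|k|^2}{R^2}\Big)^{\frac{d-1}{2}}\,\widehat f(k)\,e^{ik\cdot x},
\end{equation}
which are the partial sums themselves when $d=1$. E. M. Stein proved that they converge almost everywhere if $f\in L(\log L)^2$, see \cite{St1}, and that they can diverge almost everywhere if $f\in L^1$, see \cite{St2}. Convergence was extended to block spaces by S. Lu, M. Taibleson and G. Weiss \cite{LTW}, and by S. Sato \cite{Sa} to a space lying between $L\log L\log\log\log L$ and $L\log L$. To our knowledge, convergence in $L\log L$ has remained open for $d\geq2$, and the classical bound $S_Rf(x)=o(\log R)$ for $f\in L^1$ has not been improved.

We will show that, for every $d\geq 2$, the exponent $1/2$ suffices in both problems:
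\begin{itemize}
\item if $f\in L\sqrt{\log L}$, then $S_Rf\to f$ almost everywhere, and the corresponding weak type maximal inequality holds;
\item if $f\in L^1$, then $|S_Rf(x)|\leq(\log R)^{1/2+o(1)}$ almost everywhere.
\end{itemize}

The kernel of $S_R$ behaves like $e^{\pm iR|x|}|x|^{-d}$, and the factor $\log R$ counts its dyadic scales. We prove that a scale contributes very little as soon as $f$ is spread out down to a scale $\exp(C\sqrt{\log R})$ times smaller, even though $R$ may depend on $x$ arbitrarily. The general plan is that of Vinogradov's method for exponential sums, see \cite[Section 8.5]{IK}: Take a high power, replace the phases by polynomials, and descend along nested sets. Since $f$ has no arithmetic structure, the mean value theorem is replaced by a large values estimate. Its proof borrows the pruning idea used in list decoding by S. Kopparty, N. Ron-Zewi, S. Saraf and M. Wootters \cite{KRSW}.

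In Section \ref{sec:conv} we state the results and reduce them to an estimate at a single scale. Section \ref{sec:large} is devoted to large values of polynomial phases. In Section \ref{sec:dist} we apply it to the distance function, which completes the proof.

\section{Convergence and divergence of spherical means}\label{sec:conv}

From now on $d\geq2$, and $X$ denotes either $\TT^d=(\RR/2\pi\ZZ)^d$ or $\RR^d$. On $\RR^d$, $S_R$ is the operator with Fourier multiplier $(1-|\xi|^2/R^2)_+^{(d-1)/2}$. We write $|E|$ for Lebesgue measure, $\ell(Q)$ for the side of a cube, and $\mathcal M$ for the Hardy-Littlewood maximal operator. The positive constants $c,C$ depend at most on $d$.

\begin{defi}
Let $\Phi(u)=u\sqrt{\log(e+u)}$. The class $L\sqrt{\log L}$ consists of the functions $f$ such that $\int_X\Phi(|f|)<\infty$. For $f\in L^1(X)$, we set $S^*f=\sup_{R>0}|S_Rf|$.
\end{defi}

Note that $\Phi$ is convex, that $\Phi(u)\geq u$, and that $\Phi(2u)\leq C\Phi(u)$.

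\begin{Theo}\label{th1}
For every $f\in L^1(X)$ and every $\la>0$,
\begin{equation}\label{weak}
|\{S^*f>\la\}|\leq C\int_X\Phi\big(|f|/\la\big).
\end{equation}
If $f\in L\sqrt{\log L}$, then $S_Rf(x)\to f(x)$ almost everywhere as $R\to\infty$.
\end{Theo}

\begin{Theo}\label{th2}
If $\|f\|_{L^1(X)}\leq1$, $R_0\geq2$ and $\la\geq1$, then
\begin{equation}\label{growth}
\Big|\Big\{\sup_{R\leq R_0}|S_Rf|>\la\Big\}\Big|\leq C\,\frac{\sqrt{\log R_0}}{\la}.
\end{equation}
For every $f\in L^1(X)$ and every $\ep>0$,
\[ S_Rf(x)=o\big(\sqrt{\log R}\,(\log\log R)^{1+\ep}\big)\qquad\text{almost everywhere.}\]
\end{Theo}

\begin{rem}
For $d=1$, the examples of \cite{Ga} show that the square roots in \eqref{weak} and \eqref{growth} could not be replaced by anything of smaller order. Our proof uses the curvature of spheres and does not apply to $d=1$. For $d\geq2$, Stein's example shows that some unbounded factor is needed, but we do not know whether the exponent $1/2$ is optimal.
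\end{rem}

\subsection{Estimates at a single scale}

On $\RR^d$, the kernel of $S_R$ is $R^dK(Rx)$, where $K(x)=c\,|x|^{1/2-d}J_{d-1/2}(|x|)$. This function is bounded, and $K(x)=|x|^{-d}\,\mathrm{Re}(ae^{i|x|})+O(|x|^{-d-1})$ at infinity for some $a\in\CC$, see \cite[Chapter IV]{SW}. Fix a smooth radial function $\phi\geq0$, supported in $\{1/2\leq|x|\leq2\}$, such that $\sum_{j\in\ZZ}\phi(2^{-j}x)=1$ for $x\neq0$. Let $\psi(x)=\phi(x)|x|^{-d}$ and
\[ A_{j,R}f(x)=\int 2^{-jd}\psi\big(2^{-j}(x-y)\big)\,e^{iR|x-y|}f(y)\,dy .\]
The kernel of $S_R$ differs from $\sum_{2^jR\geq2}\phi(2^{-j}x)|x|^{-d}\,\mathrm{Re}(ae^{iR|x|})$ by at most $CR^d(1+R|x|)^{-d-1}$. Therefore, for real $f\in L^1(\RR^d)$,
\begin{equation}\label{dec}
|S_Rf|\leq C\mathcal Mf+C\sum_{j:\ 2^jR\geq2}|A_{j,R}f| .
\end{equation}

The following estimate is the main point of the paper. It will be proved in Sections \ref{sec:large} and \ref{sec:dist}.

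\begin{prop}\label{single}
There exists $c_0>0$ with the following property. Let $M$ be a power of $2$ and $2\leq M\leq H$. Let $\beta\in L^1$ be supported in $[0,1]^d$ and satisfy
\begin{equation}\label{spread}
\int_q|\beta|\leq M^{c_0}\,|q|\,\|\beta\|_1\qquad\text{for every dyadic cube $q$ of side $1/M$.}
\end{equation}
Then
\[ \Big\|\sup_{H^{3/4}\leq h\leq H}|A_{0,h}\beta|\Big\|_1\leq C\exp\Big(-c\,\frac{(\log M)^2}{\log H}\Big)\|\beta\|_1 .\]
\end{prop}

Very high frequencies are handled by a standard $L^2$ estimate.

\begin{lem}\label{L2}
For $l\geq1$, let $A^{(l)}f=\sup\{|A_{j,R}f|:\ j\in\ZZ,\ 2^l\leq2^jR<2^{l+1}\}$. Then $\|A^{(l)}f\|_2\leq C2^{-l/2}\|f\|_2$.
\end{lem}

\begin{proof}
Let $H=2^l$ and $h=2^jR\in[H,2H]$. The multiplier of $A_{j,R}$ is $m_h(2^j\xi)$, where $m_h(\xi)=\int\psi(x)e^{ih|x|-ix\cdot\xi}dx$. If $|\xi|\notin(H/2,4H)$, integration by parts shows that $m_h(\xi)$ and its derivatives of order at most $2$ in $(h,\xi)$ are $O((H+|\xi|)^{-2})$. Write $m_h(\xi)=m_h(0)e^{-|\xi|^2}+\tilde m_h(\xi)$. The first term contributes at most $CH^{-2}\mathcal Mf$ to $A^{(l)}f$. Set
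\[ w(\xi)=\int_H^{2H}\big(|\tilde m_h(\xi)|^2+|\partial_h\tilde m_h(\xi)|^2\big)\,dh .\]
The previous bounds give $w(\xi)\leq CH^{-1}\min(|\xi|^2,|\xi|^{-2})$ if $|\xi|\notin(H/2,4H)$. For the remaining $\xi$, use polar coordinates. The Fourier transform of the surface measure of the unit sphere is $O(H^{-1/2})$ at $r\xi$ for $1/2\leq r\leq2$, so Plancherel's theorem in the variable $h$ gives $w(\xi)\leq CH^{-1}$. Hence $\sum_jw(2^j\xi)\leq CH^{-1}$. We conclude by applying the inequality $\sup_{[H,2H]}|F|^2\leq C\int_H^{2H}(|F|^2+|F'|^2)$ for each $j$, summing over $j$, and using Plancherel's theorem in $x$.
\end{proof}

\subsection{Summation over the scales}

We now deduce both theorems from Proposition \ref{single}. The bad cubes are grouped according to their size relative to the scale of the kernel, as in M. Christ's weak type estimate for a fixed radius \cite{Ch}.

\begin{proof}[\bf Proof of Theorem \ref{th1}]
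\underline{The case $X=\RR^d$.} By homogeneity and the doubling property of $\Phi$, it suffices to prove that $|\{S^*f>C\}|\leq C\int\Phi(f)$ for $f\geq0$. Let $L_k=2^k$, $f_0=f\mathbf 1_{\{f\leq2\}}$, and $f_k=f\mathbf 1_{\{2^{L_{k-1}}<f\leq2^{L_k}\}}$ for $k\geq1$. Then
\begin{equation}\label{layers}
\sum_{k\geq0}\sqrt{L_k}\,\|f_k\|_1\leq C\int\Phi(f).
\end{equation}
Consider the maximal dyadic cubes $Q$ on which the mean of $f$ exceeds $1$. This mean is at most $2^d$, and $\Omega=\bigcup5Q$ has measure at most $C\|f\|_1$. Set
\[ b_{k,Q}=\Big(f_k-\frac1{|Q|}\int_Qf_k\Big)\mathbf 1_Q,\qquad b_k=\sum_Qb_{k,Q},\qquad g=f-\sum_kb_k .\]
We have $\|b_{k,Q}\|_1\leq2^{d+1}|Q|$, $\|g\|_2^2\leq2^d\|f\|_1$ and $\|b_k\|_2^2\leq2^{L_k+1}\|f\|_1$. By Lemma \ref{L2},
\[ \Big\|\sum_{l\geq1}A^{(l)}g+\sum_k\sum_{l\geq2L_k}A^{(l)}b_k\Big\|_2^2\leq C\|f\|_1 .\]
In view of \eqref{dec}, it remains to estimate, outside $\Omega$, the function
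\[ B=\sup_{R>0}\ \sum_k\ \sum_{j:\ 2\leq2^jR<4^{L_k}}|A_{j,R}b_k| .\]

For a dyadic cube $P$ and $s\geq1$, let $\beta_{k,s,P}$ be the sum of the $b_{k,Q}$ with $Q\subset P$ and $\ell(Q)=2^{-s}\ell(P)$. For fixed $k$ and $s$, summing over dyadic cubes of all sizes,
\begin{equation}\label{mass}
\sum_P\|\beta_{k,s,P}\|_1\leq2\|f_k\|_1 .
\end{equation}
If $\ell(Q)\geq2^j$, then $A_{j,R}b_{k,Q}$ is supported in $5Q$. Thus, outside $\Omega$,
\[ A_{j,R}b_k=\sum_{s\geq1}\ \sum_{\ell(P)=2^j}A_{j,R}\beta_{k,s,P}.\]
Each term satisfies
\begin{equation}\label{triv}
|A_{j,R}\beta_{k,s,P}|\leq C|P|^{-1}\|\beta_{k,s,P}\|_1\mathbf 1_{5P}.
\end{equation}
Let $\gamma=c_0/4$ and $s_k=s_0\sqrt{L_k}$, where $s_0$ is a large constant. We distinguish three kinds of terms.

(a) \emph{Terms with $s\leq s_k$.} By \eqref{mass} and \eqref{triv}, their contribution to $B$ has $L^1$ norm at most $C\sum_k\sqrt{L_k}\|f_k\|_1$.

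(b) \emph{Terms with $s>s_k$ and $\|\beta_{k,s,P}\|_1\leq2^{-\gamma s}|P|$.} For given $R$ and $k$, at most $2L_k$ values of $j$ occur. By \eqref{triv}, these terms contribute at most $C\sum_kL_k2^{-\gamma s_k}\leq C$ at every point.

(c) \emph{The other terms.} Let $\beta=\beta_{k,s,P}$. By a translation and a dilation, assume that $P=[0,1)^d$; the frequency becomes $h=2^jR\in[2,4^{L_k})$. Let $M=2^{\lfloor s/2\rfloor}$. For a dyadic cube $q$ of side $1/M$,
\[ \int_q|\beta|\leq2^{d+1}|q|\leq2^{d+1+\gamma s}|q|\,\|\beta\|_1,\]
so that \eqref{spread} holds if $s_0$ is large. Since $\beta$ has mean zero on each dyadic cube of side $2^{-s}$, the supremum of $|A_{0,h}\beta|$ over $h\leq M$ has $L^1$ norm at most $CM2^{-s}\|\beta\|_1$. The frequencies $h>M$ are covered by the intervals $[H_i^{3/4},H_i]$ with $\log_2H_i=2L_k(3/4)^i$, $i\geq0$ and $H_i\geq M$. We apply Proposition \ref{single} to each of them. Since $s^2\geq L_k$, summing over $i$ gives
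\[ \Big\|\sup_{2\leq h<4^{L_k}}|A_{0,h}\beta|\Big\|_1\leq C\big(2^{-s/2}+e^{-cs^2/L_k}\big)\|\beta\|_1 .\]
Summing over $P$, $s$ and $k$, these terms also contribute at most $C\sum_k\sqrt{L_k}\|f_k\|_1$ in $L^1$ norm.

Now \eqref{weak} follows from \eqref{layers} and Chebyshev's inequality.

\medskip
\underline{The case $X=\TT^d$.} Let $f$ be a trigonometric polynomial and $\mathcal R$ a finite set of radii. Take a smooth $\chi$ with $\mathbf 1_{[0,2\pi]^d}\leq\chi\leq\mathbf 1_{[-2\pi,4\pi]^d}$, and let $F_p(x)=\chi(x/p)f(x)$ on $\RR^d$. The multiplier being continuous, $S_RF_p-\chi(\cdot/p)S_Rf\to0$ uniformly as the integer $p$ tends to infinity. Applying \eqref{weak} to $F_p$ at level $\la/2$ and dividing by $p^d$, we obtain \eqref{weak} on $\TT^d$ for $\max_{R\in\mathcal R}|S_Rf|$. This extends to any $f\in L^1$ by taking Fej\'er means, which do not increase $\int\Phi(|f|/\la)$ because $\Phi$ is convex. Finally, let $\mathcal R$ increase to the set of positive rationals.

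\medskip
In both cases, if $f\in L\sqrt{\log L}$ and $\la>0$, then $\int\Phi(|f-f'|/\la)$ can be made arbitrarily small with $f'$ smooth and compactly supported. Since $S_Rf'\to f'$ uniformly, \eqref{weak} shows that $\limsup_R|S_Rf-f|\leq2\la$ almost everywhere. Hence $S_Rf\to f$ almost everywhere.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{th2}]
Multiply $\widehat f(\xi)$ by $\eta(\xi/R_0)$, where $\eta\in C_c^\infty$ equals $1$ on the unit ball. The resulting function $F$ satisfies $\|F\|_1\leq C$, $\|F\|_\infty\leq CR_0^d$, and $S_RF=S_Rf$ for $R\leq R_0$. Applying \eqref{weak} to $F$ gives \eqref{growth}. The second statement follows from the Borel-Cantelli lemma, with $R_0=2^{2^i}$ and $\la=2^{i/2}i^{1+\ep/2}$.
\end{proof}

\section{Large values of polynomial phases}\label{sec:large}

In this section we work in $Q_0=[0,1)^2$, and all constants are absolute. For a square $Q$ and a smooth function $F$, let
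\[ \|F\|_Q=\ell(Q)\,\max_{i=1,2}\ \sup_Q|\partial_iF| .\]
This quantity increases with $Q$, is invariant under rescaling, and is a norm on polynomials modulo constants. Recall that a polynomial of degree at most $n$ which is bounded by $1$ on $[0,1]$ is bounded by $6^n$ on $[-1,2]$ (Chebyshev), has derivative at most $2n^2$ on $[0,1]$ (Markov), and has coefficients at most $C^n$. In particular, if $Q'$ is a dyadic child of $Q$, $n\geq1$ and $\deg P\leq n$, then
\begin{equation}\label{doub}
\|P\|_Q\leq72^n\|P\|_{Q'} .
\end{equation}

The next result says that, among polynomials which correlate with a given measure, closeness on a small square nearly forces closeness on the whole of $Q_0$.

\begin{prop}\label{large}
There exist $c_1,C_1>0$ with the following property. Let $1\leq m\leq n\leq c_1J$, where $m,n,J$ are integers, let $T=2^J$ and $1/T\leq\theta\leq1/2$. Let $\mu$ be a complex measure on $Q_0$ such that $|\mu|(q)\leq|q|$ for every dyadic square $q$ of side $T^{-13}$. Let $V$ be an $m$-dimensional space of real polynomials of degree at most $n$, modulo constants. Let $\pi$ be a probability measure on a Borel set $\mathcal P\subset V$ such that
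\begin{itemize}
\item[(i)] $|\int e^{iP}d\mu|\geq\theta$ for every $P\in\mathcal P$;
\item[(ii)] for every dyadic square $Q\subset Q_0$ of side $1/T$, the set $\mathcal P$ is covered by $\mathcal N$ Borel sets of diameter at most $1$ for $\|\cdot\|_Q$.
\end{itemize}
Then there is a Borel set $E$, of diameter at most $T^{11}$ for $\|\cdot\|_{Q_0}$, such that
\[ \pi(E)\geq\mathcal N^{-1}\,T^{-3}\,\theta^{C_1mn}.\]
\end{prop}

\begin{rem}
Without (i), a volume count based on \eqref{doub} gives the factor $T^{-Cmn}$. The gain is that $1/T$ is replaced by $\theta$.
\end{rem}

\subsection{Regular squares}

\begin{defi}
Let $G\subset Q_0$ have positive measure, and let $D(Q)=|G\cap Q|/|Q|$. A dyadic square $Q\subset Q_0$ is regular for $G$ if $D(Q)\geq|G|$ and
\[ D(Q')\leq\big(\ell(Q)/\ell(Q')\big)^{1/2}D(Q)\qquad\text{for every dyadic square }Q'\subset Q.\]
\end{defi}

\begin{lem}\label{chain}
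For every such $G$ and every $J$, there are dyadic squares $Q_0\supset Q_1\supset\dots\supset Q_J$, with $\ell(Q_j)=2^{-j}$, such that at most $2\log_2(1/|G|)$ of $Q_0,\dots,Q_{J-1}$ are not regular for $G$.
\end{lem}

\begin{proof}
Start from $Q_0$. From a regular square, move to a child of largest density. From any other square $Q$, jump to a square $Q'$ which violates the displayed inequality. The density never decreases, so it remains at least $|G|$. A jump of $r$ generations multiplies it by more than $2^{r/2}$. As densities are at most $1$, the total length of the jumps is at most $2\log_2(1/|G|)$. It remains to insert the intermediate squares and to stop at generation $J$.
\end{proof}

On a regular square, $G$ satisfies a Remez inequality which does not deteriorate when its density is small. Inequalities of this type are known for fractal sets, see \cite{BB}. We give a proof because the dependence on the degree matters.

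\begin{lem}\label{remez}
If $Q$ is regular for $G$ and $p$ is a polynomial of degree at most $n$, then $|p|\geq C^{-n}\sup_Q|p|$ on at least half of $G\cap Q$.
\end{lem}

\begin{proof}
Rescale $Q$ to the unit square and assume that $\sup_Q|p|=1$. Let $u=-\log|p|\geq0$, and let $\nu$ be the normalized Lebesgue measure on $G\cap Q$. By regularity, $\nu(Q')\leq2^{j/2}|Q'|$ for dyadic squares of side $2^{-j}$. It suffices to prove that $\int u\,d\nu\leq Cn$.

Denote by $\mathbb E_j$ the averaging over dyadic intervals, or squares, of side $2^{-j}$. For $\zeta\in\CC$, the function $v(t)=-\log|t-\zeta|$ satisfies, uniformly in $\zeta$,
\[ \int_0^1v\leq\inf_{[0,1]}v+C,\qquad\int_0^1|v-\mathbb E_jv|\leq C(j+1)2^{-j}.\]
The first inequality is elementary. For the second, apply the first one, rescaled, on the three intervals closest to $\mathrm{Re}\,\zeta$, and use $|v'(t)|\leq|t-\mathrm{Re}\,\zeta|^{-1}$ on the others. By factorization, both inequalities hold, with $Cn$ in place of $C$, for the restriction of $u$ to any horizontal or vertical line on which $p\not\equiv0$.

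Choose $y_0$ with $\inf_xu(x,y_0)=0$. Then $\int u(x,y_0)\,dx\leq Cn$ and $\int u(x,y)\,dy\leq u(x,y_0)+Cn$, so that $\mathbb E_0u\leq Cn$. Averaging in one variable at a time also gives $\|u-\mathbb E_ju\|_1\leq Cn(j+1)2^{-j}$. Since $\nu$ has a bounded density,
\[ \int u\,d\nu\leq\mathbb E_0u+\sum_{j\geq0}2^{(j+1)/2}\,\|\mathbb E_{j+1}u-\mathbb E_ju\|_1\leq Cn. \qedhere\]
\end{proof}

\subsection{The pruning argument}

We will call \emph{cells} the dyadic squares of side $T^{-8}$. On a cell, only few linear phases can correlate with the measure.

\begin{lem}\label{list}
Let $\mu'$ be a complex measure on a cell $q$, such that $|\mu'|(q')\leq|q'|$ for dyadic squares $q'$ of side $T^{-13}$. The set of $\xi\in\RR^2$ with $|\xi|\leq2T^{13}$ and $|\int e^{i\xi\cdot z}d\mu'(z)|\geq\theta|q|/4$ is covered by $C\theta^{-4}$ discs of radius $T^8$.
\end{lem}

\begin{proof}
Let $\eta=T^{-8}$ and $F(\xi)=|\int e^{i\xi\cdot z}d\mu'|$. Let $\chi$ be the uniform probability density on a centered square of side $T^{-13}/10$. Then $\chi*\mu'$ is bounded by $C$ and supported in $3q$, and $|\widehat\chi|\geq1/2$ for $|\xi|\leq3T^{13}$. Plancherel's theorem gives $\int_{|\xi|\leq3T^{13}}F^2\leq C\eta^2$.

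Moreover $F$ is Lipschitz with constant $\eta^3$. Each point of our set is thus the center of a disc of radius $\theta/(8\eta)$ on which $F\geq\theta\eta^2/8$, and such a disc contributes at least $c\theta^4\eta^2$ to the integral. Hence a $1/\eta$-separated subset has at most $C\theta^{-4}$ elements.
\end{proof}

We also recall a fact from convexity. If $\Gamma\subset\RR^m$ is a symmetric convex body and $\varphi$ is a linear form with $\max_\Gamma|\varphi|\geq a>0$, then
\begin{equation}\label{slab}
\mathrm{vol}\big(\Gamma\cap\{|\varphi|\leq b\}\big)\leq\frac{mb}{a}\,\mathrm{vol}(\Gamma).
\end{equation}
Indeed, the section $\Gamma\cap\{\varphi=0\}$ is the largest of the parallel sections, by Brunn's theorem, and $\Gamma$ contains a double cone over it with vertices on $\{\varphi=\pm a\}$.

\begin{proof}[\bf Proof of Proposition \ref{large}]
We choose $c_1$ so small that $T$ is large and that $72^n$, $2m$ and the constant $C^n$ of Lemma \ref{remez} are all at most $T$.

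For $P\in\mathcal P$, let $G_P$ be the union of the cells $q$ such that $|\int_qe^{iP}d\mu|\geq\theta|q|/2$. By (i), $|G_P|\geq\theta/2$. Attach to each of the finitely many possible sets $G_P$ a chain given by Lemma \ref{chain}. There are at most $4^J2^J=T^3$ possibilities for this chain together with the set of indices $j<J$ for which $Q_j$ is regular for $G_P$. We keep a class of polynomials, of measure at least $T^{-3}$, for which these data are the same. Using (ii) for the square $Q_J$, we find inside it a set $E$ with
\[ \pi(E)\geq\mathcal N^{-1}T^{-3},\qquad E-E\subset B_J,\]
where $B_j$ is the closed unit ball of $V$ for $\|\cdot\|_{Q_j}$. By \eqref{doub}, $B_j\subset B_{j+1}\subset72^nB_j$.

Starting from $\Gamma=B_J$, we will shrink $E$ and the symmetric convex body $\Gamma$, always keeping
\[ E-E\subset\Gamma\qquad\text{and}\qquad B_0\subset\Gamma .\]
The indices $j=J-1,\dots,0$ are treated in turn. When we arrive at $j$, we have $\Gamma\subset T^{11}B_{j+1}\subset72^nT^{11}B_j\subset T^{12}B_j$, and we must obtain $\Gamma\subset T^{11}B_j$.

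\medskip
\underline{The case where $Q_j$ is not regular.} Cover $E$ by $C^{mn}$ translates of $\frac12T^{11}B_j$, keep the part of largest measure, and replace $\Gamma$ by $\Gamma\cap T^{11}B_j$. This case occurs at most $2\log_2(2/\theta)$ times. In total it multiplies $\pi(E)$ by at least $\theta^{Cmn}$.

\medskip
\underline{The case where $Q_j$ is regular.} As long as $\Gamma\not\subset T^{11}B_j$, we perform the following pruning step. Choose $P^*\in\Gamma$ and $i\in\{1,2\}$ such that $\sup_{Q_j}|\partial_iP^*|>T^{11}$, and let
\[ Z=\{z\in Q_j:\ |\partial_iP^*(z)|\geq T^{10}\}.\]
By Lemma \ref{remez}, $|Z\cap G_P|\geq\frac12|G_P\cap Q_j|\geq\theta|Q_j|/4$ for every $P\in E$. By Fubini's theorem, there is a point $z\in Z$ such that $E'=\{P\in E:\ z\in G_P\}$ has measure at least $\theta\pi(E)/4$.

Let $q\subset Q_j$ be the cell containing $z$, and fix $P_0\in E'$. For $P\in E'$, the difference $U=P-P_0$ belongs to $T^{12}B_j$. On $Q_j$, its first derivatives are therefore at most $T^{13}$ and, by Markov's inequality, its second derivatives are at most $2n^2T^{14}$. On $q$, it differs from its affine Taylor approximation at $z$ by at most $Cn^2T^{-2}\leq\theta/4$. Since $q\subset G_P$,
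\[ \Big|\int_qe^{i\nabla U(z)\cdot z'}\,e^{iP_0(z')}\,d\mu(z')\Big|\geq\theta|q|/4 .\]
Apply Lemma \ref{list} to the restriction of $e^{iP_0}\mu$ to $q$. It yields a subset of $E'$, of measure at least $c\theta^5\pi(E)$, on which $\nabla U(z)$ stays in one disc of radius $T^8$. We take this subset as the new $E$, and replace $\Gamma$ by
\[ \Gamma\cap\{P\in V:\ |\partial_iP(z)|\leq2T^8\}.\]
This body contains $E-E$ and $B_0$. By \eqref{slab} and the choice of $z$, the volume has been multiplied by at most $2mT^{-2}\leq1/T$.

\medskip
Since $\mathrm{vol}(B_J)\leq72^{mnJ}\mathrm{vol}(B_0)\leq T^{7mn}\mathrm{vol}(B_0)$, there are at most $7mn$ pruning steps, for all indices $j$ together. They multiply $\pi(E)$ by at least $(c\theta^5)^{7mn}\geq\theta^{Cmn}$. At the end, $E-E\subset T^{11}B_0$.
\end{proof}

\section{Phases given by the distance function}\label{sec:dist}

We will prove Proposition \ref{single} by letting $x$ move on a line. The distance from $y$ to the points of this line depends on two coordinates of $y$ only, which leads to the following statement in the plane $\CC$. Its constants are absolute.

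\begin{prop}\label{plane}
There exists $c_0>0$ with the following property. Let $2\leq M\leq H$, and let $I\subset\RR$ be an interval of length at most $1$. Let $\mu$ be a complex measure of total variation at most $1$, supported in
\[ \{z\in\CC:\ 1/4\leq|z-t|\leq3\ \text{ for all }t\in I\},\]
such that $|\mu|(q)\leq M^{c_0}|q|$ for every dyadic square $q$ of side at least $1/M$. Then
\begin{equation}\label{planeineq}
\int_I\ \sup_{H^{3/4}\leq h\leq H}\Big|\int e^{ih|z-t|}d\mu(z)\Big|\,dt\leq C\exp\Big(-c\,\frac{(\log M)^2}{\log H}\Big).
\end{equation}
\end{prop}

We first fix the parameters. Let $L=\log_2H$ and $J=\lfloor10^{-3}\log_2M\rfloor$. We will choose a small absolute constant $\kappa\leq10^{-7}$, and then a large one $C_0$. Since the left side of \eqref{planeineq} is at most $1$, we may assume that
\[ J^2\geq C_0L .\]
In particular $J\geq C_0$. Set
\begin{gather*}
T=2^J,\qquad\theta=T^{-\kappa},\qquad k=\lceil6L/J\rceil,\qquad N=1000k,\\
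u=\lfloor L/(500N)\rfloor,\qquad\sigma=2^{-u},\qquad n=\lceil6L/u\rceil .
\end{gather*}
Then, with $C$ independent of $\kappa$ and $C_0$,
\begin{gather}
10^{-7}J\leq u\leq J,\qquad2N\leq n\leq CL/J\leq CJ/C_0,\label{par1}\\
T\leq M^{1/1000},\qquad\sigma^{-5N}\leq H^{1/100},\qquad\sigma^{n/2}\leq H^{-3},\qquad T^{-k/2}\leq H^{-3}.\label{par2}
\end{gather}
By \eqref{par1}, if $C_0$ is large, then $n\leq c_1J$ and each factor $C^n$ met below is at most $1/\sigma$.

\subsection{Distances to collinear points}\label{sec:coll}

Fix a square $Q_*$ of side $\sigma$ which meets the support of $\mu$, so that $1/5\leq|z-t|\leq4$ on $Q_*\times I$. Fix also points $s_1,\dots,s_N\in I$ at mutual distances at least $\sigma$. For $v=(a_l,b_l)_{l\leq N}\in\RR^{2N}$, with maximum norm $|v|$, let
\[ \Lambda_v(\varphi)=\sum_{l=1}^N\big(a_l\varphi(s_l)+b_l\varphi'(s_l)\big),\qquad W_v(z)=\Lambda_v\big(t\mapsto|z-t|\big).\]
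Denote by $P_v$ the Taylor polynomial of degree $n$ of $W_v$ at the center $z_*$ of $Q_*$.

If $z_1\in Q_*$ and $z=z_1+\zeta\in Q_*$, the binomial formula gives
\begin{equation}\label{binom}
|z-t|=\sum_{p,q\geq0}\binom{1/2}{p}\binom{1/2}{q}\frac{|z_1-t|}{(z_1-t)^p(\bar z_1-t)^q}\ \zeta^p\bar\zeta^q .
\end{equation}
The coefficient of $\zeta^p\bar\zeta^q$ and its derivative in $t$ are bounded by $C^{p+q+1}$ on $I$. Consequently, if $Q\subset Q_*$ is a square of side $\tau$ and $W_v^{Q,j}$ is the Taylor polynomial of degree $j\geq0$ of $W_v$ at its center, then
\begin{equation}\label{taylor}
\sup_Q|W_v-W_v^{Q,j}|+\|W_v-W_v^{Q,j}\|_Q\leq N|v|(C\tau)^{j+1}\leq N|v|\,\tau^{j/2}.
\end{equation}

The next two lemmas show that the $P_v$ span very few dimensions on a small square, whereas all $2N$ dimensions are visible on $Q_*$. The first one is where collinearity is used: The dimension is of order $k$, instead of $k^2$ for general polynomials of degree $k$.

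\begin{lem}\label{few}
If $Q\subset Q_*$ is a square of side $\sigma/T$, then $\{P_v:\ |v|\leq H\}$ is covered by at most $H^{N/100}$ Borel sets of diameter at most $1$ for $\|\cdot\|_Q$.
\end{lem}

\begin{proof}
Let $|v|\leq H$. By \eqref{taylor} and \eqref{par2}, $\|P_v-W_v^{Q,k}\|_Q\leq2NH^{-2}\leq1/4$. Using also \eqref{taylor} with $j=0$, we get $\|W_v^{Q,k}\|_Q\leq2NH\leq H^2$.

Let $z_1$ be the center of $Q$. For $p+q\leq k$, the coefficient of $\zeta^p\bar\zeta^q$ in \eqref{binom} is the product of $|z_1-t|^{1-2k}$ by a polynomial in $t$ of degree at most $2k$. Thus $W_v^{Q,k}$ is a linear function of the $2k+1$ real numbers $\Lambda_v(|z_1-t|^{1-2k}t^j)$, $0\leq j\leq2k$. In dimension at most $2k+1$, a ball of radius $H^2$ is covered by $(1+8H^2)^{2k+1}\leq H^{10k}=H^{N/100}$ balls of radius $1/4$. The lemma follows.
\end{proof}

\begin{lem}\label{sep}
For every $v\in\RR^{2N}$, we have $|v|\leq H^{1/100}\|P_v\|_{Q_*}$.
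\end{lem}

\begin{proof}
Let $r(t)=|z_*-t|$ and $w(t)=1/(z_*-t)$. For $1\leq p\leq2N$, the $p$-th Fourier coefficient of $\alpha\mapsto P_v(z_*+\varrho e^{i\alpha})$ is a polynomial in $\varrho$ of degree at most $n$, bounded by $C\|P_v\|_{Q_*}$ on $[0,\sigma/2]$. By \eqref{binom}, its coefficient of $\varrho^p$ is $\binom{1/2}{p}\Lambda_v(rw^p)$. Since $|\binom{1/2}{p}|\geq1/(4p^2)$,
\[ Y:=\max_{1\leq p\leq2N}|\Lambda_v(rw^p)|\leq C^n\sigma^{-2N}\|P_v\|_{Q_*}.\]

We now recover $v$ by Hermite interpolation. The numbers $w_l=w(s_l)$ have modulus between $1/4$ and $5$, and are at mutual distances at least $\sigma/16$. Fix $l$, and let $\varphi(w)=\prod_{l'\neq l}(w-w_{l'})^2$. Then $|\varphi(w_l)|\geq(\sigma/16)^{2N}$ and $|\varphi'(w_l)|\leq CN\sigma^{-1}|\varphi(w_l)|$. Since $w'=w^2$,
\begin{align*}
\Lambda_v\big(rw\,(w-w_l)\varphi(w)\big)&=b_l\,r(s_l)\,w_l^3\,\varphi(w_l),\\
\Lambda_v\big(rw\,\varphi(w)\big)&=\big(a_l\,r(s_l)\,w_l+O(N\sigma^{-1}|b_l|)\big)\,\varphi(w_l).
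\end{align*}
Expanding in powers of $w$, both left sides are bounded by $C^NY$. This bounds first $b_l$ and then $a_l$, and gives
\[ |v|\leq C^N\sigma^{-2N-1}Y\leq C^n\sigma^{-4N-1}\|P_v\|_{Q_*}\leq\sigma^{-5N}\|P_v\|_{Q_*}.\]
We conclude by \eqref{par2}.
\end{proof}

\subsection{End of the proof}

\begin{proof}[\bf Proof of Proposition \ref{plane}]
Let $c_0=\kappa/6000$. As $M\leq T^{2000}$, we have $M^{c_0}\leq\theta^{-1/3}$. We will show that the left side of \eqref{planeineq} is at most $\ep=\theta^{1/(3N)}$. This suffices, since $\ep\leq2^{-c\kappa J^2/L}$ by \eqref{par1}. Assume the contrary.

\medskip
\underline{Taking a high power.} There are measurable functions $h:I\to[H^{3/4},H]$ and $g:I\to\CC$, with $|g|=1$, such that $\Psi(z)=\int_Ig(t)e^{ih(t)|z-t|}dt$ satisfies $\int\Psi\,d\mu>\ep$. By H\"older's inequality, $\int|\Psi|^Nd|\mu|\geq\ep^N=\theta^{1/3}$. Since $N$ is even, expanding the power gives
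\[ \int_{I^N}\Big|\int e^{iF_{\mathbf t}}\,d|\mu|\Big|\,d\mathbf t\geq\theta^{1/3},\qquad\text{where}\quad F_{\mathbf t}(z)=\sum_{l=1}^N(-1)^lh(t_l)\,|z-t_l| .\]
Let $\Sigma$ be the set of $\mathbf t\in I^N$ whose coordinates are at mutual distances at least $\sigma$. Its complement has measure at most $N^2\sigma\leq\theta^{1/3}/2$, and the integrand is at most $1$. Hence the integral over $\Sigma$ is at least $\theta^{1/3}/2$.

\medskip
\underline{Localization.} At most $C\sigma^{-2}$ dyadic squares of side $\sigma$ meet the support of $\mu$. For one of them, $Q_*$, the measure $\mu_*=M^{-c_0}\sigma^{-2}\mathbf 1_{Q_*}|\mu|$ satisfies
\[ \int_\Sigma\Big|\int e^{iF_{\mathbf t}}d\mu_*\Big|\,d\mathbf t\geq c\,\theta^{2/3}\geq4\theta .\]
Since $\sigma T^{-13}\geq T^{-14}\geq1/M$, we have $\mu_*(q)\leq|q|/|Q_*|$ for every dyadic $q\subset Q_*$ of side $\sigma T^{-13}$. In particular $\mu_*$ has mass at most $1$, so that
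\begin{equation}\label{good}
\Big|\int e^{iF_{\mathbf t}}d\mu_*\Big|\geq2\theta
\end{equation}
on a subset of $\Sigma$ of measure at least $\theta$.

Let $\rho=H^{-3/5}$, and divide $I$ into at most $2/\rho$ intervals of length at most $\rho$. Some product of $N$ of these intervals contains a set $\mathcal E\subset\Sigma$ on which \eqref{good} holds, with
\begin{equation}\label{sizeE}
|\mathcal E|\geq\theta\,(\rho/2)^N .
\end{equation}
Fix a point $(s_1,\dots,s_N)\in\mathcal E$, and use the notation of Section \ref{sec:coll}.

\medskip
\underline{Reduction to polynomials.} For $\mathbf t\in\mathcal E$, define $v(\mathbf t)=(a_l,b_l)_{l\leq N}$ by
\[ a_l=(-1)^lh(t_l),\qquad b_l=a_l\,(t_l-s_l).\]
Then $|v(\mathbf t)|\leq H$. Taylor's formula in $t$ gives $|F_{\mathbf t}-W_{v(\mathbf t)}|\leq CNH\rho^2$ on $Q_*$. Together with \eqref{taylor}, this yields
\[ \sup_{Q_*}|F_{\mathbf t}-P_{v(\mathbf t)}|\leq CNH^{-1/5}\leq\theta .\]
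Hence $|\int e^{iP_{v(\mathbf t)}}d\mu_*|\geq\theta$ for every $\mathbf t\in\mathcal E$.

We rescale $Q_*$ to $Q_0$ and apply Proposition \ref{large} to $\mu_*$. The space $V=\{P_v\}$ has dimension $m=2N$ modulo constants, by Lemma \ref{sep}. We take for $\mathcal P$ the set of the $P_v$ with $|v|\leq H$ which satisfy (i), and for $\pi$ the law of $P_{v(\mathbf t)}$ when $\mathbf t$ is uniform in $\mathcal E$. By Lemma \ref{few}, (ii) holds with $\mathcal N\leq H^{N/100}$. Since $nJ\leq CL$, we can fix the absolute constant $\kappa$ so that $\theta^{C_1mn+1}\geq H^{-N/100}$. Using \eqref{sizeE} and $T^{-3}\geq H^{-N/100}$, we obtain a set $\mathcal E'\subset\mathcal E$ such that
\begin{equation}\label{lower}
|\mathcal E'|\geq H^{-3N/100}(\rho/2)^N=\big(H^{-0.63}/2\big)^N
\end{equation}
and $\|P_{v(\mathbf t)}-P_{v(\mathbf t')}\|_{Q_*}\leq T^{11}$ for all $\mathbf t,\mathbf t'\in\mathcal E'$.

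\medskip
\underline{The contradiction.} By Lemma \ref{sep} and \eqref{par2}, for $\mathbf t,\mathbf t'\in\mathcal E'$,
\[ |v(\mathbf t)-v(\mathbf t')|\leq T^{11}H^{1/100}\leq H^{1/40}.\]
But $t_l-s_l=b_l/a_l$, with $|b_l|\leq|a_l|$ and $|a_l|\geq H^{3/4}$. Therefore $|t_l-t'_l|\leq2H^{1/40-3/4}$ for every $l$, and
\[ |\mathcal E'|\leq\big(2H^{-0.725}\big)^N .\]
As $H$ is large, this contradicts \eqref{lower}.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{single}]
Assume that $\|\beta\|_1=1$, and partition $\RR^d$ into cubes of diameter $1/8$ with sides parallel to the axes. Only boundedly many pairs $(\Delta,\Delta')$ of these cubes contain points $x\in\Delta$, $y\in\Delta'$ with $\psi(x-y)\beta(y)\neq0$. For such a pair, $1/4\leq|x-y|\leq3$ on $\Delta\times\Delta'$. By Fourier inversion, $\psi(x-y)$ is an integrable superposition of the functions $e^{ix\cdot\xi}e^{-iy\cdot\xi}$, and \eqref{spread} is unchanged if $\beta$ is multiplied by $e^{-iy\cdot\xi}$. It is therefore enough to estimate
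\begin{equation}\label{last}
\int_\Delta\ \sup_{H^{3/4}\leq h\leq H}\Big|\int_{\Delta'}e^{ih|x-y|}\beta(y)\,dy\Big|\,dx .
\end{equation}
Write $x=(t,x')$ and $y=(y_1,y')$, and fix $x'$, so that $t$ ranges over an interval $I$. Let $\mu$ be the image of $\beta\mathbf 1_{\Delta'}\,dy$ under the map $y\mapsto z=y_1+i|y'-x'|$. Then $|x-y|=|z-t|$.

Let $q\subset\CC$ be a square of side $\tau\geq1/M$. Its preimage in $\Delta'$ is defined by confining each of $y_1$ and $|y'-x'|$ to an interval of length $\tau$. Since $d\geq2$, this preimage meets at most $C\tau^2M^d$ dyadic cubes of side $1/M$, and \eqref{spread} gives $|\mu|(q)\leq CM^{c_0}|q|$. Thus Proposition \ref{plane} applies to $\mu/C$. Integrating in $x'$ gives the required bound for \eqref{last}.
\end{proof}

\end{document}
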